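\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\def\D{{\mathbb D}}
\def\H{{\mathbb H}}
\def\Z{{\mathbb Z}}
\def\hC{\widehat{\mathbb C}}
\DeclareMathOperator{\diam}{diam}

\title[Bending laminations]{Bending laminations of quasicircles and of infinite surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a hyperbolic Riemann surface, possibly the disk or a surface of infinite type. A quasi-Fuchsian deformation of $X$ determines two bending laminations on $X$. We prove that a pair of measured laminations arises from a uniformly wiggly deformation if and only if the pair fills uniformly and its mass at small scales stays uniformly below $\pi$. This extends the existence theorem of Bonahon and Otal beyond surfaces of finite type. For the disk it is the counterpart in hyperbolic space of a theorem of Merlin and Schlenker on anti-de Sitter quasicircles.

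The main estimate bounds the dilatation of the deformation in terms of local data of the two laminations. The bound does not involve the topology of $X$.
\end{abstract}

\maketitle

\section{Introduction}

A {\it parametrized quasicircle} $u$ is the restriction to $S^1=\partial\D$ of a quasiconformal homeomorphism $F$ of $\hC=\partial_\infty\H^3$. The curve $u(S^1)$ bounds two domains, $\Omega_+=F(\D)$ and $\Omega_-$. Over each of them lies a convex pleated plane called its {\it dome}, and the two domes bound the convex hull of the curve. Pulling back their bending measures by $u$ gives two measured laminations of $\D$, the {\it bending pair} $(\beta_+(u),\beta_-(u))$.

Let $X=\D/\Gamma$ be a Riemann surface with its conformal hyperbolic metric; the group $\Gamma$ may be trivial or infinitely generated. We call $u$ a {\it quasi-Fuchsian deformation} of $X$ if it conjugates $\Gamma$ to a group of M\"obius transformations. The bending pair then consists of measured laminations on $X$. The bending problem, which goes back to Thurston, asks which pairs occur.

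For closed $X$ the answer is due to Bonahon and Otal \cite{BO}: apart from the Fuchsian case, the pair must fill $X$ and have no closed leaf of weight at least $\pi$. Lecuire \cite{Lecuire} extended their work to manifolds with compressible boundary. Dular and Schlenker proved that a non-Fuchsian convex cocompact structure is determined by its bending lamination \cite{DS1}, and recently that it is determined by the metric on the boundary of its convex core \cite{DS2}.

Much less is known without a finitely generated group. Bonsante, Danciger, Maloni and Schlenker \cite{BDMS} prescribed the induced metrics on the domes of a quasicircle. Merlin and Schlenker \cite{MS} proved that two bounded, strongly filling laminations of $\D$ are the bending pair of a quasicircle in anti-de Sitter space, and they raised the corresponding question for $\H^3$. As far as we know it has remained open. The compactness argument of \cite{BO} uses the double limit theorem \cite{Thurston} on a fixed surface and gives no bound that is uniform in the genus. We answer the question, and we do so for every $\Gamma$.

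For a measured lamination $\lambda$, let $\lambda[E]$ be the mass of the leaves that meet a set $E$. Let $i(\lambda,\sigma)$ be the mass of the leaves that meet a geodesic segment $\sigma$ transversely.

\begin{definition}
Let $r,\eta\in(0,1)$ and $L>0$. A pair $(\lambda_+,\lambda_-)$ of measured laminations of $\D$ is {\it $(r,\eta,L)$-admissible} if
\begin{itemize}
\item[(A1)] $\lambda_\pm[\Delta]\leq\pi-\eta$ for every closed disk $\Delta$ of radius $r$, and
\item[(A2)] $i(\lambda_+,\sigma)+i(\lambda_-,\sigma)\geq1$ for every geodesic segment $\sigma$ of length $L$.
\end{itemize}
A pair on $X$ is {\it admissible} if its lift satisfies these conditions for some $r,\eta,L$.
\end{definition}

Condition (A1) implies that $\lambda_\pm$ are bounded, and (A2) is the strong filling condition of \cite{MS}. We also need a uniform way of saying that $u$ is not Fuchsian. Adapting a term of Bishop and Jones \cite{BJ}, we call $u$ {\it uniformly wiggly} if no sequence $M_n\circ u\circ M_n'$, with $M_n$ M\"obius and $M'_n\in\mathrm{Aut}(\D)$, converges uniformly to a parametrization of a round circle. We prove (see Theorem \ref{thm:exist} and Proposition \ref{prop:converse})

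\begin{theorem}\label{thm:A}
Let $X$ be any hyperbolic Riemann surface. A pair of measured laminations on $X$ is the bending pair of a uniformly wiggly quasi-Fuchsian deformation of $X$ if and only if it is admissible.
\end{theorem}

The proof rests on the following estimate, which is of interest for closed surfaces as well (see Theorem \ref{thm:bound}).

\begin{theorem}\label{thm:B}
There is $K=K(r,\eta,L)$ such that every parametrized quasicircle with an $(r,\eta,L)$-admissible bending pair extends to a $K$-quasiconformal homeomorphism of $\hC$.
\end{theorem}

The next statement shows that infinitely many angles can be prescribed independently, and that the uniformity in (A1) is needed.

\begin{corollary}\label{cor:cover}
Let $X$ be a covering of a closed hyperbolic surface $S$, and let $a,b$ be two multicurves that fill $S$. Give each component of their preimages in $X$ an angle in $[\eta,\pi)$. The resulting pair is the bending pair of a quasi-Fuchsian deformation of $X$ if and only if the supremum of the angles is less than $\pi$.
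\end{corollary}

Our approximation step is related to the description of bounded laminations by \v Sari\'c \cite{Saric}. He cuts a surface along a locally finite family of geodesics and records a lamination by its weights on a train track. The weights are masses of boxes of geodesics, and boundedness of the lamination becomes a bound on their supremum. Uniform statements are then proved by moving the base point and taking limits. Since a supremum bound is a local condition, weights can be edited far away without losing it. In Section 3 we edit weights in a similar spirit to replace an admissible pair by pairs on closed surfaces with uniform constants, where the theorem of \cite{BO} applies. Approximation by reflection groups is also the strategy of \cite{MS}, and the enlargement of a group by right-angled reflections goes back to Scott \cite{Scott}. Sections 4 and 5 prove Theorem \ref{thm:B} by a length--area argument, applied where the domes are most distorted relative to $\D$. Section 6 passes to the limit.

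We do not address uniqueness, and we do not describe the bending pairs of quasicircles that are not uniformly wiggly. In particular, a surface with a cusp has no admissible pair (see Lemma \ref{lem:cusp}).

\section{Domes of quasicircles}

A measured lamination of $\D$ is a Radon measure on the space of geodesics whose support is a geodesic lamination. Convergence is always weak* convergence.

The dome of $\Omega_\pm$ is the boundary in $\H^3$ of the convex hull of $\hC\setminus\Omega_\pm$. We use the following standard facts.
\begin{itemize}
\item[(D1)] With its path metric the dome is a hyperbolic plane $\D_\pm$. The pleating map $f_\pm:\D_\pm\to\H^3$ is $1$-Lipschitz and extends continuously to the ideal boundary. A pleating map and its bending measure determine each other up to isometry, and the map depends continuously on the measure \cite{EM}.
\item[(D2)] There are a universal $K_0$ and a $K_0$-quasiconformal map $\Omega_\pm\to\D_\pm$ that extends the identification of the boundaries (Sullivan; see \cite{EM}).
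\item[(D3)] There is a universal $B_0$ such that the bending leaves that meet a closed unit disk of $\D_\pm$ have mass at most $B_0$ \cite{Bridgeman}.
\end{itemize}
We identify $\partial_\infty\D_\pm$ with $S^1$ by $u$. A pair of points of $S^1$ then determines a geodesic in each of $\D$, $\D_+$ and $\D_-$, and $\beta_\pm(u)$ is a measured lamination of both $\D$ and $\D_\pm$.

Fix $o\in\H^3$ and use the ball model centered at $o$. Diameters of subsets of the closed ball are Euclidean. The {\it size} of $w\in\D_\pm$ is
$$
\rho(w)=e^{-d(o,f_\pm(w))}.
$$

\begin{lemma}\label{lem:straight}
Let $\tau$ be a geodesic segment of $\D_\pm$, and let $\theta$ be the bending mass that crosses its interior.
\begin{itemize}
\item[(a)] If $\theta<\pi$, then $d(f_\pm(w),f_\pm(w'))\geq\cos(\theta/2)\,d(w,w')$ for $w,w'\in\tau$.
\item[(b)] In all cases $\diam f_\pm(\tau)\leq C(1+\theta)\max_\tau\rho$, with $C$ universal.
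\end{itemize}
\end{lemma}

\begin{proof}
By finite approximation of the bending measure, it is enough to prove (a) for the endpoints of a piecewise geodesic path with total turning at most $\theta$. Choose a unit vector $\nu$ based on the path such that the turning before $\nu$ and the turning after $\nu$ are both at most $\theta/2$. Let $\phi$ be the signed distance to the plane orthogonal to $\nu$. The function $\phi$ is convex where it is positive. Hence, after $\nu$, the angle between the path and $\nabla\phi$ does not increase along the geodesic pieces, and at a corner it increases by at most the turning. Therefore $\phi$ grows at rate at least $\cos(\theta/2)$. The part before $\nu$ is symmetric, and (a) follows.

For (b), cut $\tau$ into at most $1+\theta$ segments whose interiors are crossed by mass at most $1$. By (a) and the Morse lemma, the image of each is within a bounded Hausdorff distance of a geodesic segment. A geodesic segment at distance $t$ from $o$ has diameter at most $Ce^{-t}$.
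\end{proof}

\begin{lemma}\label{lem:area}
If $\{w_i\}$ is a $1$-separated subset of $\D_\pm$, then $\sum_i\rho(w_i)^2\leq C$, with $C$ universal.
\end{lemma}

\begin{proof}
The nearest point retraction maps $\Omega_\pm$ onto the dome and is $1$-Lipschitz for the Thurston metric of $\Omega_\pm$ (see \cite{KP}). At a point that retracts to $f_\pm(w)$, the Thurston metric is the visual metric from $f_\pm(w)$, which is at most $\rho(w)^{-1}$ times the visual metric from $o$. The area formula gives $\int_{\D_\pm}\rho^2\leq4\pi$. Finally, $\log\rho$ is $1$-Lipschitz.
\end{proof}

The following continuity property is well known for limit sets (see Keen and Series \cite{KS}).

\begin{lemma}\label{lem:cont}
Suppose that $u_n$ extend to $K$-quasiconformal maps of $\hC$ and converge uniformly to an embedding $u$. Then $u$ extends to a $K$-quasiconformal map and $\beta_\pm(u_n)\to\beta_\pm(u)$.
\end{lemma}

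\begin{proof}
The first claim is the compactness of $K$-quasiconformal maps. For the second it is enough to treat the upper domes.

These domes are uniformly quasi-isometrically embedded. Indeed, extend $u_n$ to a uniformly bi-Lipschitz homeomorphism of $\H^3$ \cite{TV}. Take the image of a surface equidistant from the plane bounded by $S^1$, on the side of $\D$ and at a large distance depending only on $K$. This image lies outside the convex set bounded by the dome and within a bounded distance of it. The nearest point retraction maps it onto the dome, is $1$-Lipschitz, and moves its points a bounded distance.

Parametrize the upper dome of $u_n$ by a pleating map $f_n:\D\to\H^3$ with boundary values $u_n\circ k_n^{-1}$, where $k_n$ fixes three points. By (D2) the $k_n$ are uniformly quasisymmetric. Using (D3) and the previous paragraph, we pass to a subsequence such that $k_n\to k$, $\beta_+(u_n)\to\beta$ and $f_n\to f$, where $f$ has boundary values $u\circ k^{-1}$. The convex sets bounded by the domes converge to the corresponding set for $u$, which has non-empty interior. Their boundary path metrics therefore converge, and $f$ is an isometric parametrization of the upper dome of $u$. By (D1) its bending measure is $k_*\beta$. Thus $\beta=\beta_+(u)$.
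\end{proof}

\section{Weights on boxes and approximation by closed surfaces}

From now on $C$ denotes constants that depend only on $r,\eta,L$. By (A1) there is $B=B(r)$ such that $\lambda_\pm[\Delta]\leq B$ for every closed unit disk $\Delta$. By (A2), for every segment $\sigma$,
\begin{equation}\label{eq:fill}
i(\lambda_+,\sigma)+i(\lambda_-,\sigma)\geq\frac{|\sigma|}{L+1}-1 .
\end{equation}

\begin{lemma}\label{lem:cusp}
A Fuchsian group that preserves an admissible pair has no parabolic elements.
\end{lemma}

\begin{proof}
Suppose that $z\mapsto z+1$ preserves the pair in the upper half-plane. No leaf crosses its translate, so every leaf that meets $\{\mathrm{Im}\,z>1/2\}$ is vertical. The vertical leaves have zero mass, since otherwise the mass meeting the unit disk about $iy$ would tend to infinity with $y$. This contradicts (A2).
\end{proof}

\begin{proposition}\label{prop:approx}
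Let $(\lambda_+,\lambda_-)$ be an $(r,\eta,L)$-admissible pair that is invariant under a finitely generated torsion-free Fuchsian group $G$, with $\D/G$ non-compact. There are closed surface groups $G_N\supset G$ and $G_N$-invariant pairs $(\lambda_+^N,\lambda_-^N)$ converging to $(\lambda_+,\lambda_-)$, all of which are $(r',\eta,L')$-admissible. The constants $r'$ and $L'$ depend only on $r,\eta,L$.
\end{proposition}

\begin{proof}
We construct a polygon, assign weights, and then verify the two conditions.

\vskip .2cm
\noindent{\it The polygon.} Let $N$ be a large even integer, and suppose first that $G$ is non-trivial. It is convex cocompact by Lemma \ref{lem:cusp}. For a component $I$ of the complement of its limit set in $S^1$, choose an upper half-plane coordinate in which $I=(0,\infty)$ and the stabilizer of $I$ is generated by $z\mapsto e^{\ell}z$. Put $x_j=e^{j\ell/N}$ and $J_j=[x_{j-1},x_{j+1})$. The {\it wall} $s_j$ is the geodesic with endpoints $x_je^{\pm a}$, where $a$ is chosen so that $s_j$ is orthogonal to $s_{j+1}$. We make these choices $G$-equivariantly. If $G$ is trivial, take $x_j=e^{2\pi ij/N}$, and let the walls extend the sides of the regular right-angled $N$-gon, with $s_j$ centered in the direction of $x_j$.

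The walls bound a right-angled convex polygon $P$ with $P/G$ compact, and these polygons exhaust $\D$ as $N\to\infty$. Seen from any one wall, the configuration converges to a model that does not depend on $G$. In the model $x_j=j$, and $s_j$ is the semicircle with center $j$ and radius $1/\sqrt2$. The {\it depth} of a point of $P$ is its distance from $\partial P$. For $N$ large we have the following, with constants independent of $G$.
\begin{itemize}
\item[(P1)] Only consecutive walls meet, the sides of $P$ have length between $1$ and $2$, and the arc of $S^1$ behind $s_j$ lies in $J_j$.
\item[(P2)] From a point of depth $t$, every $J_j$ has visual size at most $Ce^{-t}$.
\item[(P3)] Given $R$, there is $R'$ such that every segment of length $R'$ in $P$ contains a point of depth at least $R$.
\end{itemize}
The first two properties are read from the model. If (P3) failed, a limit of segments would be a complete geodesic inside the model polygon. This is impossible, since that polygon lies in $\{\mathrm{Im}\,z\geq1/2\}$.

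Let $W$ be the group generated by the reflections in the walls. Its translates of $P$ tile $\D$, and $W\rtimes G$ is cocompact. Map $W\rtimes G$ to $(\Z/2\Z)^2$ by sending $G$ to $0$, the reflections in even walls to $(1,0)$, and the reflections in odd walls to $(0,1)$. The kernel $G_N$ contains $G$, preserves orientation and is torsion-free. It is therefore a closed surface group.

\vskip .2cm
\noindent{\it The weights.} Choose $R$ large, in a way specified below, and take $R'\geq2$ as in (P3). We define $\lambda_+^N$; to define $\lambda^N_-$, exchange even and odd.

For $j$ even, the {\it target} of a point of $J_j$ is the wall $s_j$. The target of a point of the limit set is the point itself. Discard a leaf $g$ of $\lambda_+$ if the targets of its endpoints are walls at distance less than $R'$. Otherwise let $\hat g$ be the geodesic that is orthogonal to each target which is a wall, and ends at each target which is a point. Push $\lambda_+$ forward by $g\mapsto\hat g$. Thus the common perpendicular of $s_j$ and $s_{j'}$, if it is kept, receives the mass of the box of geodesics $J_j\times J_{j'}$. In addition, give each odd wall the weight $1$. These two kinds of weights play the roles of the connector and cuff weights of \cite{Saric}.

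The assignment of targets preserves the cyclic order weakly, and two geodesics orthogonal to the same wall are equal or disjoint. By (P1), it follows that the geodesics $\hat g$ do not cross each other or the odd walls. Each $\hat g$ is invariant under the reflections in the walls that it crosses. The weights therefore extend uniquely to a $W$-invariant measure $\lambda_+^N$, supported on a lamination and also invariant under $G$.

Corresponding endpoints of $g$ and $\hat g$ are equal or lie in the same arc $J_j$. By (P2), from a point of depth $t$ they are at visual distance at most $Ce^{-t}$. A leaf that reaches depth $R'+C$ is not discarded. These two observations give $\lambda^N_\pm\to\lambda_\pm$. They also allow us to choose $R$ such that, if $y\in P$ has depth at least $R$ and $\hat g$ passes within $r/2$ of $y$, then $g$ passes within $r$ of $y$. Consequently
\begin{equation}\label{eq:deep}
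\lambda_\pm^N\bigl[\overline B(y,r/2)\bigr]\leq\pi-\eta\quad\text{when $y$ has depth at least $R$.}
\end{equation}

\vskip .2cm
\noindent{\it Condition} (A1). Consider the leaves of $\lambda_+^N$ that meet a disk of radius $r'$. They are pairwise disjoint. So, if $r'$ is small in terms of $r$ and $R'$, they remain within $r/2$ of each other for a distance $R'+1$ in both directions.

Suppose one of them is not a translate of a wall. It is made of arcs that cross tiles and have length at least $R'$. By (P3) it passes, within distance $R'$ of the disk, through a point of depth at least $R$ in some tile. Then \eqref{eq:deep} bounds the total mass by $\pi-\eta$. Otherwise all the leaves are translates of odd walls. These are uniformly separated, so for $r'$ small there is at most one, and the mass is at most $1<\pi-\eta$.

\vskip .2cm
\noindent{\it Condition} (A2). A segment that meets a translate of a wall transversely is crossed by mass at least $1$. Any other segment $\sigma$ lies in one tile, which we may take to be $P$.

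By \eqref{eq:fill} there is $L_1$ such that each segment of length $L_1$ is crossed by $\lambda_++\lambda_-$ with mass at least $4B+1$. By (P3), if $|\sigma|\geq L'$ with $L'$ large, then $\sigma$ contains a segment $\sigma'$ of length $L_1$ whose depth is as large as we please. Leaves of total mass at least $1$ cross $\sigma'$ and stay at distance more than $1$ from its endpoints. When the depth is large these leaves $g$ are not discarded, and by (P2) the geodesics $\hat g$ still cross $\sigma'$.
\end{proof}

\section{Comparing the disk with the domes}

In this section and the next, $u$ is a parametrized quasicircle whose bending pair $(\lambda_+,\lambda_-)$ is $(r,\eta,L)$-admissible. We compare $\D$ and $\D_\pm$ by the usual correspondence of ideal triples.

\begin{definition}
Points $q\in\D$ and $w\in\D_\pm$ {\it correspond}, written $q\sim w$, if three points of $S^1$ cut it into arcs whose harmonic measures are $\frac14,\frac14,\frac12$ as seen from $q$, and are the same as seen from $w$.
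\end{definition}

Let $\gamma$ be an oriented geodesic of $\D$, and let $\gamma^\pm$ be the geodesic of $\D_\pm$ with the same endpoints. Each ideal point on the right of $\gamma$ has an orthogonal projection to $\gamma$ and one to $\gamma^\pm$, and the two projections correspond. This defines a homeomorphism $\gamma\to\gamma^\pm$, which we call the {\it matching}.

\begin{lemma}\label{lem:side}
Let $q\sim w$ and $q'\sim w'$, with $w,w'\in\D_\pm$.
\begin{itemize}
\item[(a)] If $q$ is at distance more than $1$ from a geodesic $g$, then $w$ is on the same side of $g^\pm$ or within distance $1$ of it. The same holds with the roles of $q$ and $w$ exchanged.
\item[(b)] The leaves of $\lambda_\pm$ that meet $[q,q']$ have mass at most $C(1+d(w,w'))$. Those that meet $[w,w']$ have mass at most $C(1+d(q,q'))$.
\end{itemize}
\end{lemma}

\begin{proof}
The closed arc behind a geodesic at distance at least $1$ has harmonic measure less than $1/4$. So the arc behind $g$ contains at most one of the three points that define the correspondence. Its complement contains two of them, and hence has harmonic measure at least $1/4$ from $w$. This gives (a).

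By (a), a leaf that meets $[q,q']$ passes within $1$ of $q$ or $q'$ in $\D$, or within $1$ of $[w,w']$ in $\D_\pm$. The first bound in (b) follows from (A1) and (D3). The second is symmetric.
\end{proof}

Define the {\it distortion} of $u$ by
$$
A=1+\sup\bigl\{d(q,q'):\ q\sim w,\ q'\sim w',\ d(w,w')\leq2\bigr\},
$$
where $w$ and $w'$ lie in the same dome and both domes are allowed.

\begin{lemma}\label{lem:A}
The distortion is finite, and $u$ extends to a quasiconformal map of $\hC$ whose dilatation is bounded in terms of $A$.
\end{lemma}

\begin{proof}
By (D2), the identification $h:\partial_\infty\D_\pm\to\partial_\infty\D$ is quasisymmetric. The compactness of normalized quasisymmetric maps with a fixed constant shows that $A<\infty$.

Choose upper half-plane coordinates in which $h(\infty)=\infty$. The point $x+it\in\D_\pm$ corresponds to the two points over $h(x)$ at heights $h(x+t)-h(x)$ and $h(x)-h(x-t)$. The ratio of these heights is therefore between $e^{-A}$ and $e^A$. By the Beurling--Ahlfors theorem and (D2), $u$ has extensions $\D\to\Omega_+$ and $\hC\setminus\overline\D\to\Omega_-$ with dilatation bounded in terms of $A$. They glue along $S^1$, which is removable.
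\end{proof}

Fix a maximal $1$-separated set in each dome and call its points {\it net points}. The next lemma is the area half of the length--area argument.

\begin{lemma}\label{lem:energy}
There are measurable functions $R_\pm$ on $\D$ with $\int_\D R_\pm^2\leq CA$ such that $\rho(w)\leq R_\pm(q)$ whenever $w\in\D_\pm$ corresponds to a point within distance $1$ of $q$.
\end{lemma}

\begin{proof}
For a net point $w_i$, let $N_i\subset\D$ be the set of points that correspond to some point of $\overline B(w_i,1)$. Its hyperbolic diameter is at most $A$.

Take a regular ideal polygon centered at $w_i$ whose sides are at distance more than $2$ from $w_i$; the number of sides is a universal constant. By Lemma \ref{lem:side}(a), $N_i$ lies within distance $1$ of the ideal polygon in $\D$ with the same vertices. That polygon lies within a bounded distance of its sides. Hence $N_i$ lies within a bounded distance of a bounded number of segments of length at most $CA$. The open $2$-neighborhood $U_i$ of $N_i$ thus has area at most $CA$. Put
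$$
R_\pm^2=e^2\sum_i\rho(w_i)^2\,\mathbf 1_{U_i}
$$
and apply Lemma \ref{lem:area}.
\end{proof}

\section{The uniform bound on the dilatation}

We now bound $A$, which proves Theorem \ref{thm:B} by Lemma \ref{lem:A}. If $A$ is large, one dome compresses a long segment of $\D$. We study the geodesics perpendicular to this segment. The other dome forces the two ends of a typical perpendicular to have nearby images under $u$, while (A1) forces the images to be far apart.

\begin{theorem}\label{thm:bound}
There is $A_0=A_0(r,\eta,L)$ such that $A\leq A_0$.
\end{theorem}

\begin{proof}
We will choose a large integer $k$, then a small $\delta>0$, and then assume that $A$ is large in terms of both. The constants $C$ do not depend on $k$, $\delta$ or $A$.

\vskip .2cm
\noindent{\it Step 1: normalization.} Choose $q_0\sim w_0$ and $q_1\sim w_1$ with $d(w_0,w_1)\leq2$ and $d(q_0,q_1)\geq A/2$. By symmetry we may assume that $w_0,w_1\in\D_+$. Take $o=f_+(w_0)$ as the center of the ball model. Lemma \ref{lem:side}(b) gives
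\begin{equation}\label{eq:few}
i(\lambda_+,[q_0,q_1])\leq C .
\end{equation}

Let $\mathcal P$ be the set of points of $[q_0,q_1]$ at distance more than $1$ from both ends. Its length is at least $A/3$. For $p\in\mathcal P$, let $\gamma_p$ be the geodesic through $p$ perpendicular to $[q_0,q_1]$, parametrized by arclength with $\gamma_p(0)=p$. Call its endpoints $x_p$ and $y_p$. It separates $q_0$ from $q_1$, so by Lemma \ref{lem:side}(a),
\begin{equation}\label{eq:near}
\gamma_p^+\ \text{passes within distance $3$ of}\ w_0 .
\end{equation}

\vskip .2cm
\noindent{\it Step 2: the tails are short.} The matching sends the segments $\gamma_p([j,j+1])$, $j\in\Z$, to segments $\sigma^\pm_{p,j}$ that subdivide $\gamma_p^\pm$. By Lemma \ref{lem:side}(b), each is crossed by bending mass at most $C$. Lemma \ref{lem:straight}(b) then gives
\begin{equation}\label{eq:piece}
\diam f_\pm(\sigma)\leq C\max_\sigma\rho\quad\text{for every segment }\sigma\subset\sigma^\pm_{p,j}.
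\end{equation}
By Lemma \ref{lem:energy}, the maximum of $\rho$ on $\sigma^\pm_{p,j}$ is at most $\int_j^{j+1}R_\pm(\gamma_p(s))\,ds$.

Let $T_\pm(p)$ be the sum of $\diam f_\pm(\sigma^\pm_{p,j})$ over all $j\geq k$ and $j<-k$. The Cauchy--Schwarz inequality yields
$$
T_\pm(p)^2\leq C\Bigl(\int_{|s|\geq k}R_\pm(\gamma_p(s))\,ds\Bigr)^2\leq Ce^{-k}\int_{-\infty}^\infty R_\pm(\gamma_p(s))^2\cosh s\,ds .
$$
The area element of $\D$ in the coordinates $(p,s)$ is $\cosh s\,ds\,dp$. Hence $\int_{\mathcal P}T_\pm^2\,dp\leq Ce^{-k}A$ by Lemma \ref{lem:energy}. It follows that, outside a subset of $\mathcal P$ of measure at most $A/12$,
\begin{equation}\label{eq:tails}
T_+(p)+T_-(p)\leq Ce^{-k/2}.
\end{equation}

\vskip .2cm
\noindent{\it Step 3: the lower dome brings the endpoints together.} Call a net point {\it large} if its size is at least $\delta/e$. By Lemma \ref{lem:area}, each dome has at most $C\delta^{-2}$ large net points. Every point of size at least $\delta$ is within distance $1$ of one of them.

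Fix a large net point $v\in\D_-$. Suppose that $q=\gamma_p(s)$ and $q'=\gamma_{p'}(s')$, with $|s|,|s'|\leq k$, both correspond to points of $\overline B(v,1)$. By Lemma \ref{lem:side}(b), the leaves of $\lambda_-$ that meet $[q,q']$ have mass at most $C$. A leaf that crosses $[p,p']$ meets one of $[p,q]$, $[q,q']$, $[q',p']$. So $i(\lambda_-,[p,p'])\leq Ck$. Together with \eqref{eq:few} and \eqref{eq:fill}, this gives $d(p,p')\leq Ck$.

Therefore, outside a set of $p$ of measure at most $Ck\delta^{-2}$,
\begin{equation}\label{eq:small}
\rho<\delta\quad\text{on }\sigma^-_{p,j}\text{ for }-k\leq j<k .
\end{equation}
Call $p$ {\it good} if \eqref{eq:tails} and \eqref{eq:small} hold. For $A$ large the good points have measure at least $A/6$. Adding the diameters of all the pieces of $f_-(\gamma_p^-)$ and using \eqref{eq:piece}, we obtain
\begin{equation}\label{eq:close}
|u(x_p)-u(y_p)|\leq C(e^{-k/2}+k\delta)\quad\text{for good }p .
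\end{equation}

\vskip .2cm
\noindent{\it Step 4: a segment of the upper dome with little bending.} Assume that $\delta<e^{-3}$. Let $\tau_p=[w_p',w_p'']$ be the smallest segment of $\gamma_p^+$ that contains all its points of size at least $\delta$. It exists by \eqref{eq:near}, it passes within $3$ of $w_0$, and its endpoints have size $\delta$. The two remaining rays of $\gamma^+_p$ have size at most $\delta$. By \eqref{eq:piece} and \eqref{eq:tails}, their images have diameter at most $C(e^{-k/2}+k\delta)$. Hence \eqref{eq:close} implies
\begin{equation}\label{eq:close2}
|f_+(w'_p)-f_+(w''_p)|\leq C(e^{-k/2}+k\delta)\quad\text{for good }p .
\end{equation}

We claim that, for $A$ large, some good $p$ satisfies
\begin{equation}\label{eq:claim}
i(\lambda_+,\tau_p)\leq\pi-\eta/2 .
\end{equation}
Choose $D=D(r)$ such that a geodesic crossing both $\gamma_p$ and $\gamma_{p'}$, with $d(p,p')\geq D$, passes within $r$ of the midpoint of $[p,p']$. By (A1), the leaves of $\lambda_+$ that cross both have mass at most $\pi-\eta$.

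There is a $D$-separated set of at least $A/(12D)$ good points. To each of them assign a pair of large net points of $\D_+$, within distance $1$ of $w'_p$ and $w''_p$ respectively. There are at most $C\delta^{-4}$ pairs. So some pair $(v',v'')$ is assigned to points $p_1<\dots<p_m$ with $m\geq A\delta^4/C$.

Call a leaf of $\lambda_+$ {\it exceptional} if it passes within distance $1$ of $v'$ or $v''$ in $\D_+$. The exceptional leaves have mass at most $2B_0$. Let $E_n$ be the union of the two closed arcs of $S^1$ between $\gamma_{p_n}$ and $\gamma_{p_{n+1}}$. A leaf has an endpoint in at most four of the sets $E_n$. Thus for some $n$, the exceptional leaves with an endpoint in $E_n$ have mass at most $8B_0/(m-1)$. This is at most $\eta/2$ when $A$ is large.

Now let $g$ be a leaf that crosses $\tau_{p_n}$. If $g$ is not exceptional, it separates $v'$ from $v''$. It then also separates the endpoints of $\tau_{p_{n+1}}$, so it crosses both $\gamma_{p_n}$ and $\gamma_{p_{n+1}}$. If $g$ is exceptional and does not cross $\gamma_{p_{n+1}}$, it has an endpoint in $E_n$. Adding the two bounds proves \eqref{eq:claim} for $p=p_n$.

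\vskip .2cm
\noindent{\it Step 5: the contradiction.} For this $p$, Lemma \ref{lem:straight}(a) shows that $f_+|_{\tau_p}$ is bi-Lipschitz with a constant that depends only on $\eta$. Its image passes within distance $3$ of $o$. By the Morse lemma, the geodesic from $f_+(w'_p)$ to $f_+(w''_p)$ passes within a distance of $o$ that depends only on $\eta$. Both endpoints are at distance $\log(1/\delta)$ from $o$. So there is $c=c(\eta)>0$ such that, for $\delta$ small,
$$
|f_+(w'_p)-f_+(w''_p)|\geq c .
$$
Choose $k$ and then $\delta$ so that the right-hand side of \eqref{eq:close2} is less than $c$. These choices depend only on $r,\eta,L$, and they give a contradiction once $A$ exceeds a bound that depends only on $r,\eta,L$.
\end{proof}

\section{Realizing admissible pairs}

We use the following case of Bonahon and Otal \cite[Th\'eor\`eme 1]{BO}. Let $\mu_+,\mu_-$ be measured laminations on a closed hyperbolic surface. Suppose that every closed leaf has weight less than $\pi$, and that $i(\mu_+,\nu)+i(\mu_-,\nu)>0$ for every non-zero measured lamination $\nu$. Then $(\mu_+,\mu_-)$ is the bending pair of a quasi-Fuchsian deformation of the surface. An admissible pair on a closed surface satisfies both hypotheses.

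\begin{theorem}\label{thm:exist}
An $(r,\eta,L)$-admissible pair on a hyperbolic Riemann surface $X$ is the bending pair of a uniformly wiggly quasi-Fuchsian deformation $u$ of $X$. The map $u$ extends to a $K(r,\eta,L)$-quasiconformal homeomorphism of $\hC$.
\end{theorem}

\begin{proof}
If $X=\D/\Gamma$ is closed, $u$ is given by \cite{BO}. Otherwise write $\Gamma$ as an increasing union of finitely generated subgroups $\Gamma_n$, none of which is cocompact. Apply Proposition \ref{prop:approx} to each $\Gamma_n$ and take a diagonal sequence; the weak* topology is metrizable. We obtain closed surface groups containing $\Gamma_n$, and invariant $(r',\eta,L')$-admissible pairs $(\lambda^n_+,\lambda^n_-)$ that converge to $(\lambda_+,\lambda_-)$.

By \cite{BO}, the $n$-th pair is the bending pair of a parametrized quasicircle $u_n$ that conjugates $\Gamma_n$ to a group of M\"obius transformations. Normalize $u_n$ to fix three points. By Theorem \ref{thm:B}, the $u_n$ have quasiconformal extensions with a common bound on the dilatation. A subsequence converges uniformly to a parametrized quasicircle $u$, whose bending pair is $(\lambda_+,\lambda_-)$ by Lemma \ref{lem:cont}. For $\gamma\in\Gamma$, the map $u_n\gamma u_n^{-1}$ is the restriction of a M\"obius transformation for all large $n$. The same is therefore true of $u\gamma u^{-1}$, and $u$ is a deformation of $X$. In both cases Theorem \ref{thm:B} gives the bound on the dilatation.

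Finally, suppose that $M_n\circ u\circ M_n'$ converges to an embedding. The bending pairs of these maps satisfy (A2). The geodesics that meet a fixed segment of length $L$ form a compact set. By Lemma \ref{lem:cont}, the limiting bending pair gives this set mass at least $1$. So the limit is not a round circle.
\end{proof}

It remains to prove that the conditions are necessary.

\begin{proposition}\label{prop:converse}
The bending pair of every parametrized quasicircle $u$ satisfies {\rm(A1)} for some $r$ and $\eta$. If $u$ is uniformly wiggly, it also satisfies {\rm(A2)} for some $L$.
\end{proposition}

\begin{proof}
Normalize the maps $M\circ u\circ M'$ to fix three points. They form a relatively compact family of parametrized quasicircles with a common bound on the dilatation, and Lemma \ref{lem:cont} applies to its limits.

If (A1) fails, then for one of the two signs there are disks of radius $1/n$ that meet mass more than $\pi-1/n$. Move their centers to the origin and pass to a limit. We obtain a quasicircle with a bending leaf of weight at least $\pi$. The two extreme support planes along this leaf bound two round disks in the same complementary domain, and the closures of these disks cover $\hC$. The other complementary domain is then empty, which is impossible.

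If (A2) fails for every $L$, there are arbitrarily long segments crossed by total mass less than $1$. Subdividing them, we find segments whose lengths tend to infinity and whose crossing masses tend to $0$. Move their midpoints to the origin and pass to a limit. We obtain a quasicircle and a complete geodesic $\gamma$ that crosses neither bending lamination. By Lemma \ref{lem:straight}(a), $f_+(\gamma^+)$ and $f_-(\gamma^-)$ are geodesics of $\H^3$. They have the same endpoints, so the two domes meet. Support planes of the two domes at a common point bound disjoint round disks, one in $\Omega_+$ and one in $\Omega_-$. Since the planes meet, the disks are complementary. The limiting curve is thus a round circle, and $u$ is not uniformly wiggly.
\end{proof}

Theorem \ref{thm:A} follows from Theorem \ref{thm:exist} and Proposition \ref{prop:converse}.

\begin{proof}[Proof of Corollary \ref{cor:cover}]
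We may take the components of $a$ and $b$ to be geodesics. Distinct lifts of the components of $a$ to $\D$ are uniformly separated, and the same holds for $b$. So (A1) holds exactly when the supremum of the angles is less than $\pi$. The complementary regions of $a\cup b$ are finitely many polygons, so a long enough segment crosses at least $1/\eta$ lifts. This gives (A2). Now apply Theorem \ref{thm:exist} and Proposition \ref{prop:converse}.
\end{proof}

\end{document}
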